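# Rational threefolds with maximal boundary and no toric model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ducat conjectured that every maximal log Calabi–Yau pair on a rational threefold has a toric model. We show that every smooth intersection of two quadrics in $\mathbb P^5$ carries a counterexample, and that these examples fall into uncountably many crepant birational classes. We also disprove the related conjecture of Enwright–Figueroa–Moraga in every dimension $n\ge3$. The obstruction comes from pencils with a fixed anticanonical divisor, which Bernasconi–Filipazzi–Patakfalvi–Tsakanikas used to disprove the log canonical Beauville–Bogomolov decomposition. We prove that crepant birational maps deform along such pencils.

## 1. Introduction

We work over $\mathbb C$. A *Calabi–Yau pair* is a projective log canonical (lc) pair $(X,D)$ with $D$ reduced and $K_X+D\sim0$. It carries a rational volume form $\Omega$ with $\operatorname{div}\Omega=-D$, unique up to a scalar. Two such pairs are *crepant birational* if some birational map identifies their volume forms up to a scalar.

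A pair *has a toric model*, or is *log rational*, if it is crepant birational to $\mathbb P^n$ with its coordinate hyperplanes. Such a pair is *maximal*: a dlt modification has a zero-dimensional stratum. The problem of characterizing the pairs with a toric model goes back to Shokurov. The proposed answers are the following.

**Conjecture 1** (Ducat [Duc, Conjecture 1.4]). A maximal Calabi–Yau pair on a rational threefold has a toric model.

**Conjecture 2** (Enwright–Figueroa–Moraga [EFM, Conjecture 1.1]). An $n$-dimensional Calabi–Yau pair has a toric model if its dual complex is a PL sphere $S^{n-1}$ and all its dlt strata, including the variety itself, are rational.

### Previous results

Maximal surface pairs have toric models [GHK, Proposition 1.3]. Ducat proved Conjecture 1 for $X=\mathbb P^3$ [Duc, Theorem 1.2]. Loginov–Moraga–Vasilkov showed that a general rational smooth Fano threefold has some boundary with a toric model [LMV].

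To our knowledge, all previously known maximal pairs without a toric model violate the hypotheses of the conjectures. They have an irrational stratum, as in the examples of Kaloghiros and Svaldi [Kal], or a dual complex that is not a sphere [MM]. The recent papers [AFMY, MO] give obstructions to the stronger property of being of cluster type. Failure of that property does not exclude a toric model, as the case of $\mathbb P^3$ shows.

### New results

Recall that a smooth intersection of two quadrics in $\mathbb P^5$ is a rational Fano threefold.

**Theorem A.** *Let $X\subset\mathbb P^5$ be any smooth complete intersection of two quadrics. There is a normal surface $D\in|-K_X|$, with exactly one singular point, such that:*

1. *$(X,D)$ is a maximal Calabi–Yau pair. It is crepant birational to a simple normal crossing (snc) Calabi–Yau pair whose strata are all rational and whose dual complex is $S^2$.*
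2. *$(X,D)$ is not crepant birational to any Calabi–Yau pair $(\mathbb P^3,\Delta)$. In particular, it has no toric model.*
3. *If $(X,D)$ is crepant birational to a Calabi–Yau pair on a smooth intersection of two quadrics $X'$, then $X'\cong X$.*

**Corollary B.** *Conjecture 1 is false: maximal Calabi–Yau pairs on rational threefolds form uncountably many crepant birational classes. Conjecture 2 is false in every dimension $n\ge3$, even for snc pairs.*

### Method

The key construction of [BFPT, §4.2] is a pencil of Fano hypersurfaces that all contain the same anticanonical divisor. The boundary is constant, yet the family is birationally nontrivial. We turn such a family into an invariant of one of its members.

Let $(X,D)$ be a Calabi–Yau pair with $X$ smooth, and let $0\in T$ be a smooth pointed curve. A *boundary-fixing deformation* of $(X,D)$ is a smooth projective morphism $\mathcal X\to T$ with central fibre $X$, together with an effective divisor $\mathcal D$, such that:

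- $K_{\mathcal X}+\mathcal D\sim_T0$ and $\mathcal D|_X=D$;
- there is a $T$-isomorphism $\iota:D\times T\to\mathcal D$ that is the identity over $0$;
- $\operatorname{Pic}\mathcal X\to\operatorname{Pic}X$ is surjective.

To *shrink* $T$ means to replace it by an affine Zariski neighbourhood of $0$.

**Theorem C.** *Let $(X,D)$ and $(X',D')$ be crepant birational Calabi–Yau pairs of dimension $n$, with $X$ and $X'$ smooth. Let $\mathcal X\to T$ be a boundary-fixing deformation of $(X,D)$. Embed $X'\subset\mathbb P^N$ by the complete linear system of a very ample line bundle $A$ with $H^1(X',A^m)=0$ for all $m\ge1$.*

*After shrinking $T$, there is a smooth projective family $\mathcal X'\subset\mathbb P^N\times T$ with central fibre $X'$ that is birational to $\mathcal X$ over $T$. In particular, if $X'=\mathbb P^n$, then the generic fibre of $\mathcal X\to T$ is rational over $\mathbb C(T)$.*

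No base change occurs in Theorem C. Obstructions to rationality over the non-closed field $\mathbb C(T)$ therefore become obstructions to toric models over $\mathbb C$. We use the obstruction of Hassett–Tschinkel [HT] and Benoist–Wittenberg [BW].

Our factorization of crepant maps follows ideas of Kawamata [Kaw] and Corti–Kaloghiros [CK]. The lifting of flips to families is modelled on Kollár–Mori [KM92] and de Fernex–Hacon [dFH]. A different deformation statement, for the cluster type property of Fano threefolds, is [MO, Theorem 1.1].

### Standard tools

Besides Kawamata–Viehweg vanishing and the base point free theorem, we use the following.

- **(M1)** For a $\mathbb Q$-factorial klt pair whose boundary is big over the base, the minimal model program (MMP) with scaling exists and terminates [BCHM, Corollary 1.4.2].
- **(M2)** Let $(W,B)$ be $\mathbb Q$-factorial dlt, and projective and birational over a normal variety $X$. If $K_W+B\sim Z$ with $Z$ effective and exceptional over $X$, then the MMP over $X$ with ample scaling terminates and contracts $Z$ [Bir, Theorem 1.8].
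- **(M3)** Let $Y$ be a normal Cartier divisor in a normal $\mathbb Q$-factorial variety $\mathcal Y$, and let $\Delta\ge0$ not contain $Y$. If $(Y,\Delta|_Y)$ is klt, then $(\mathcal Y,Y+\Delta)$ is plt near $Y$. The reduced part of a plt boundary is normal [KM98, 5.50, 5.51].
- **(M4)** On a klt variety, the sheaf of a $\mathbb Q$-Cartier Weil divisor is Cohen–Macaulay [KM98, 5.25].

## 2. Factoring a crepant birational map

In §§2–3 we are in the setting of Theorem C. Identify the function fields and volume forms of the two pairs. The log discrepancy of a prime divisor $E$ over $X$ is
$$a(E)=1+\operatorname{ord}_E\Omega\in\mathbb Z_{\ge0}.$$

Choose a smooth projective $W$, with birational morphisms to $X$ and $X'$, on which $\operatorname{div}\Omega$ has snc support. Write $\operatorname{div}\Omega=Z-B_W$, with $Z$ and $B_W$ effective and without common components. Then $B_W$ is reduced, and $Z$ is exceptional over both $X$ and $X'$. Put
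$$V=W\setminus\operatorname{Supp}Z.$$

Call a normal projective variety $Y$ an *admissible model* if it contains $V$ as a dense open subset and $\Omega$ has no zeros on $Y$. We then write $B_Y=-\operatorname{div}\Omega$. The pair $(Y,B_Y)$ is Calabi–Yau.

**Lemma 2.1.** *If $Y$ is admissible, then $Y\setminus V$ has codimension at least $2$, and every lc centre of $(Y,B_Y)$ meets $V$.*

*Proof.* The pair $(W,B_W+Z_{\rm red})$ is lc. If the centre of $E$ on $W$ lies in $Z$, then
$$a(E)=a(E;W,B_W+Z_{\rm red})+\operatorname{ord}_E(Z+Z_{\rm red})\ge2 .$$
So every $E$ with $a(E)\le1$ has a centre on $V$. This applies to all lc places and to all prime divisors of $Y$. ∎

We use this lemma to identify Weil divisors, and their spaces of sections, on all admissible models.

**Proposition 2.2.** *There is a diagram*
$$X\xleftarrow{\ \pi\ }Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_r\xrightarrow{\ \psi\ }X'$$
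*in which the $Y_i$ are $\mathbb Q$-factorial klt admissible models and $\pi,\psi$ are birational morphisms. Each dashed arrow is the flip of an extremal ray for some klt pair, with flipping locus disjoint from $V$.*

*Proof.* We have $K_W+B_W\sim Z$. Apply (M2) over $X$ and over $X'$. Every contracted curve lies in the transform of $Z$, so $V$ is untouched. We obtain $\mathbb Q$-factorial klt admissible models $Y_0\to X$ and $Y'\to X'$.

Let $A_0$ be ample on $Y_0$ and let $A'$ be very ample on $Y'$. For large $m$, the divisor $A'-A_0/m$ is ample on $Y'$. Hence $A'\sim_{\mathbb Q}A_0/m+G$, where $G\ge0$ contains no lc centre on $Y'$. By Lemma 2.1 it contains none on $Y_0$ either.

Write $B=B_{Y_0}$ and take rational numbers $0<\delta\ll\varepsilon\ll1$. Then $(Y_0,B+\varepsilon G)$ is lc, so $(Y_0,(1-\delta)(B+\varepsilon G))$ is klt. Add to this boundary a general effective $\mathbb Q$-divisor in the ample class $\varepsilon A_0/m+\delta(B+\varepsilon G)$. The result is a big klt boundary $\Delta_0$ with
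$$K_{Y_0}+\Delta_0\sim_{\mathbb Q}\varepsilon A'.$$

Run its MMP using (M1). The system $|A'|$ has no base points on $V$, so every contracted curve misses $V$. By Lemma 2.1 all steps are flips. On the last model $Y_r$, the big divisor $A'$ is nef, hence semiample. It defines a morphism $Y_r\to Y'$, which we compose with $Y'\to X'$. ∎

## 3. Proof of Theorem C

Shrink $T$ so that it has a regular function $t$ whose only zero is a simple zero at $0$, and so that $\mathcal X$ has a rational $(n+1)$-form $\Theta$ with divisor $-\mathcal D$. After scaling, $\operatorname{Res}_X(\Theta/t)=\Omega$.

An *extension* of an admissible model $Y$ is a normal $\mathbb Q$-factorial variety $\mathcal Y$, projective over a shrinking of $T$ and birational to $\mathcal X$ over it, such that:

- **(E1)** its scheme-theoretic central fibre is $Y$, and $\mathcal Y\dashrightarrow\mathcal X$ induces the given birational map $Y\dashrightarrow X$;
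- **(E2)** $\Theta$ has no zeros on $\mathcal Y$;
- **(E3)** the restriction $\operatorname{Cl}\mathcal Y\to\operatorname{Cl}Y$ is surjective.

Since $Y$ is a normal Cartier divisor, $\mathcal Y$ is smooth along $Y_{\rm reg}$. So the restriction in (E3) is defined. Taking residues shows that $\mathcal B=-\operatorname{div}\Theta$ restricts to $B_Y$.

We first extend $Y_0$, which is where the constancy of the boundary is used. We then extend the flips one at a time.

### 3.1. Extending $Y_0$

Let $E_1,\dots,E_q$ be the exceptional divisors of $\pi$. They satisfy $a(E_j)\le1$. Call an ideal sheaf on $X$ *special* if it has the form
$$I=\{\varphi\in\mathcal O_X:\operatorname{ord}_{E_j}\varphi\ge m_j\text{ for all }j\}$$
for some integers $m_j\ge0$.

**Lemma 3.1.** *A special ideal $I$ is trivial outside $D$. Let $U$ be a variety and let $\rho,\rho':U\to X$ be morphisms. Suppose that $\rho^{-1}(D)=\rho'^{-1}(D)$ as schemes and that $\rho=\rho'$ on this subscheme. Then $\rho^{-1}I\cdot\mathcal O_U=\rho'^{-1}I\cdot\mathcal O_U$.*

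*Proof.* Let $x\in X$ be a closed point, $x_1,\dots,x_n$ local parameters at $x$, and $g$ a local equation of $D$. Let $E$ be one of the $E_j$ whose centre contains $x$, and put $k_E=\operatorname{ord}_E(dx_1\wedge\dots\wedge dx_n)\ge1$. The inequality $a(E)\le1$ says that $k_E\le\operatorname{ord}_Eg$. In particular, the centre of $E$ lies in $D$.

The form $\omega=dx_2\wedge\dots\wedge dx_n$ restricts to zero on $E$, because the centre of $E$ has dimension at most $n-2$. Hence, for any nonzero rational function $\varphi$, the form
$$\frac{d\varphi}{\varphi}\wedge\omega=\frac{\partial_1\varphi}{\varphi}\,dx_1\wedge\dots\wedge dx_n$$
is regular at the generic point of $E$. The same argument applies to each $\partial_i$, so
$$\operatorname{ord}_E\partial_i\varphi\ge\operatorname{ord}_E\varphi-k_E\ge\operatorname{ord}_E\varphi-\operatorname{ord}_Eg .$$
Iterating, we obtain for every multi-index $\nu$
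$$\varphi\in I_x\ \Longrightarrow\ g^{|\nu|}\partial^\nu\varphi\in I_x.\tag{1}$$

Both pulled-back ideals are trivial outside $\rho^{-1}(D)$. At a closed point $u\in\rho^{-1}(D)$ over $x$, write $\rho'^*x_i=\rho^*x_i+\rho^*(g)h_i$. Taylor's formula in $\widehat{\mathcal O}_{U,u}$ gives
$$\rho'^*\varphi=\sum_\nu\frac{h^\nu}{\nu!}\,\rho^*\big(g^{|\nu|}\partial^\nu\varphi\big).$$
Ideals of $\widehat{\mathcal O}_{U,u}$ are closed and completion is faithfully flat, so (1) gives one inclusion. The other follows by symmetry. ∎

A *chart* is a variety $U$ with étale $T$-morphisms $\alpha:U\to\mathcal X$ and $\beta:U\to X\times T$ satisfying two conditions:

- $\alpha^{-1}(\mathcal D)=\beta^{-1}(D\times T)$, and $\alpha=\iota\circ\beta$ on this subscheme;
- $\alpha=\beta$ on the fibre over $0$.

**Lemma 3.2.** *After shrinking $T$, the images of finitely many charts cover $\mathcal D$.*

*Proof.* The map $\iota$ and the identity of $X$ agree on $D$. They therefore glue to an isomorphism
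$$\sigma:S=(D\times T)\cup(X\times0)\longrightarrow S'=\mathcal D\cup X .$$
Fix $x\in D$ and étale coordinates $x_i$ on a neighbourhood $X^\circ$ of $x$. Transport the functions $x_i|_S$ to $S'$ by $\sigma$, and lift them to a neighbourhood $\mathcal X^\circ$ of $x$ in $\mathcal X$. The lifts define a map $\mathcal X^\circ\to\mathbb A^n\times T$. It is étale at $x$, because its restriction to the central fibre is. Shrink $\mathcal X^\circ$ so that it is étale, and set
$$U=\mathcal X^\circ\times_{\mathbb A^n\times T}(X^\circ\times T),$$
with projections $\alpha$ and $\beta$.

Near the point $(x,(x,0))$, the graph of $\sigma$ is a section of both étale maps $\alpha^{-1}(S')\to S'$ and $\beta^{-1}(S)\to S$. After shrinking $U$, both preimages equal this graph, and $U$ is a chart. Finitely many such charts cover $D$. By properness they cover $\mathcal D$ after shrinking $T$. ∎

**Proposition 3.3.** *The model $Y_0$ has an extension.*

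*Proof.* On each chart consider the smooth morphism $\rho=\mathrm{pr}_X\circ\beta$. Given a special ideal $I$, take $\rho^{-1}I\cdot\mathcal O_U$ on each chart and the unit ideal on $\mathcal X\setminus\mathcal D$. By Lemma 3.1 these agree on the overlaps $U\times_{\mathcal X}U'$. By étale descent they define an ideal $\mathcal I\subset\mathcal O_{\mathcal X}$, and $\mathcal I\cdot\mathcal O_X=I$.

Since $X$ is smooth, there is an effective exceptional Cartier divisor $F$ on $Y_0$ with $-F$ ample over $X$ [KM98, 2.62]. After replacing $F$ by a multiple, $Y_0$ is the blow-up of the special ideal $I=\pi_*\mathcal O(-F)$, and $I\cdot\mathcal O_{Y_0}=\mathcal O(-F)$.

Let $\mathcal Y$ be the blow-up of $\mathcal I$. Blowing up commutes with flat base change, so on each chart
$$\mathcal Y\times_{\mathcal X}U\cong Y_0\times_XU.\tag{2}$$
Thus $\mathcal Y$ is normal with central fibre $Y_0$. Under (2), the divisor of $\Theta$ is the pullback of $K_{Y_0/X}-\pi^*D=-B_{Y_0}$. This proves (E1) and (E2).

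Choose $c>0$ with every $cE_j$ Cartier. Choose $m$ so large that every $\mathcal O(-mF-cE_j)$ is generated over $X$. The direct image of this sheaf is a special ideal, which extends to an ideal $\mathcal I_j$ as above. By (2), the ideals $\mathcal I$ and $\mathcal I_j$ define Cartier divisors $\mathcal F$ and $\mathcal F_j$ on $\mathcal Y$. The $\mathbb Q$-Cartier divisor
$$\mathcal E_j=(\mathcal F_j-m\mathcal F)/c$$
is, on each chart, the pullback of $E_j$. So it is reduced and restricts to $E_j$, and the $\mathcal E_j$ cover the exceptional locus.

After shrinking $T$, every component of $\mathcal E_j$ meets the central fibre and hence contains $E_j$. By (2), $\mathcal E_j$ is smooth at the generic point of $E_j$, so it is prime. Therefore $\operatorname{Cl}\mathcal Y$ is generated by $\operatorname{Pic}\mathcal X$ and the $\mathcal E_j$, and $\mathcal Y$ is $\mathbb Q$-factorial. Finally, (E3) holds because $\operatorname{Cl}Y_0$ is generated by $\operatorname{Pic}X$ and the $E_j$. ∎

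### 3.2. Extending the flips

**Proposition 3.4.** *If $Y=Y_i$ has an extension $\mathcal Y$, then $Y^+=Y_{i+1}$ has an extension.*

*Proof.* **Step 1: the contraction.** Let $c_0:Y\to\overline Y$ be the flipping contraction, and let $M$ be the pullback of an ample divisor on $\overline Y$. Kawamata–Viehweg vanishing gives $R^1c_{0*}\mathcal O_Y=0$. After replacing $M$ by a multiple, it is base point free and $H^1(Y,M)=0$. By (E3) and $\mathbb Q$-factoriality, we may also assume that it is the restriction of a Cartier divisor $\mathcal M$.

The sections of $M$ lift to $\mathcal M$, so $\mathcal M$ is base point free after shrinking $T$. It defines a contraction $c:\mathcal Y\to\overline{\mathcal Y}$ onto a normal variety, and $\mathcal M$ is the pullback of an ample divisor. On $Y$, the maps $c$ and $c_0$ have the same fibres. By Zariski's main theorem, $c$ is birational, and the open set $\mathcal V$ on which it is an isomorphism contains $V$.

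**Step 2: a plt boundary.** Let $\mathcal A$ be an ample Cartier divisor on $\mathcal Y$. For large $m$, the sheaf $c_*\mathcal O(m\mathcal M-\mathcal A)$ is globally generated, so $|m\mathcal M-\mathcal A|$ has no base points on $\mathcal V$. By Lemma 2.1, it has a member $\mathcal G$ that contains neither $Y$ nor any lc centre of $(Y,B_Y)$. For rational numbers $0<\delta\ll\varepsilon\ll1$, put
$$\Delta=(1-\delta)(\mathcal B+\varepsilon\mathcal G).$$
Then $(Y,\Delta|_Y)$ is klt. By (M3), $(\mathcal Y,Y+\Delta)$ is plt and $(\mathcal Y,\Delta)$ is klt after shrinking $T$. Moreover
$$K_{\mathcal Y}+\Delta\sim_{\mathbb Q}(1-\delta)\varepsilon\mathcal G-\delta\mathcal B$$
is negative on the flipping ray.

**Step 3: the new family.** By (M1), run the $(K_{\mathcal Y}+\Delta)$-MMP over $\overline{\mathcal Y}$. Bigness is automatic because $c$ is birational. We reach a $\mathbb Q$-factorial model $\mathcal Y^+$, containing $\mathcal V$, on which $K_{\mathcal Y^+}+\Delta^+$ is semiample over $\overline{\mathcal Y}$.

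No divisor is extracted. Hence $\Theta$ has no zeros on $\mathcal Y^+$, and the central fibre $\widetilde Y=\operatorname{div}(t)$ is the strict transform of $Y$. Since $Y\sim0$, this MMP is also a $(K_{\mathcal Y}+Y+\Delta)$-MMP. Thus $(\mathcal Y^+,\widetilde Y+\Delta^+)$ is plt, and $\widetilde Y$ is normal by (M3).

**Step 4: its central fibre.** The variety $\mathcal Y^+$ is smooth along $\widetilde Y_{\rm reg}$. Taking the residue of $\Theta/t$ shows that $\Omega$ has no zeros on $\widetilde Y$. So $\widetilde Y$ is admissible, and by Lemma 2.1 it is isomorphic to $Y^+$ in codimension one.

Consider $L=K_Y+\Delta|_Y+\ell M$ for large $\ell$. Since $L$ is negative on the flipping ray, its transform on $Y^+$ is ample. Its transform on $\widetilde Y$ is the restriction of $K_{\mathcal Y^+}+\Delta^++\ell\mathcal M$, hence is semiample. The two section rings agree, so we get a small projective birational morphism $\widetilde Y\to Y^+$. It is an isomorphism because $Y^+$ is $\mathbb Q$-factorial.

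This proves (E1) and (E2). Condition (E3) persists because $\mathcal Y$ and $\mathcal Y^+$ share the neighbourhood $\mathcal V$ of $V$, and $\operatorname{Cl}Y=\operatorname{Cl}V=\operatorname{Cl}Y^+$. ∎

### 3.3. End of the proof

By induction, $Y_r$ has an extension $\mathcal Y$. It is klt near $Y_r$ by (M3). Put $H=\psi^*A$, and use (E3) to choose a rank one reflexive sheaf $\mathcal H$ on $\mathcal Y$ whose class restricts to that of $H$.

By (M4), $\mathcal H$ is Cohen–Macaulay, and hence so is $\mathcal H|_{Y_r}$. This restriction agrees with $H$ on the smooth locus, so it is isomorphic to $H$. By Nakayama's lemma, $\mathcal H$ is invertible after shrinking $T$.

Both $Y_r$ and $X'$ have rational singularities, so $H^1(Y_r,H^m)=H^1(X',A^m)=0$ for $m\ge1$. Thus all sections of $H^m$ lift to $\mathcal H^m$, and $\mathcal H$ is globally generated after shrinking $T$. The family
$$\mathcal X'=\operatorname{Proj}\bigoplus_{m\ge0}H^0(\mathcal Y,\mathcal H^m)$$
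is flat over $T$, with central fibre $\operatorname{Proj}\bigoplus_m H^0(X',A^m)=X'$. The contraction $\mathcal Y\to\mathcal X'$ is birational, since the two varieties have the same dimension. After a final shrinking, $\mathcal X'$ is smooth over $T$, and lifts of a basis of $H^0(X',A)$ embed it in $\mathbb P^N\times T$.

For $(X',A)=(\mathbb P^n,\mathcal O(1))$ this gives $\mathcal X'=\mathbb P^n\times T$. Theorem C is proved. ∎

## 4. A parity obstruction

We use the following results of Benoist–Wittenberg over a field $k$ of characteristic zero. The first is [BW, Theorem 4.7]; see also [HT]. The other two are in [BW, §§3–4] and are needed only for Theorem A(3).

- **(B1)** A smooth complete intersection of two quadrics in $\mathbb P^5_k$ is $k$-rational if and only if it contains a line defined over $k$.
- **(B2)** A smooth projective geometrically rational threefold $M$ has a commutative $k$-group scheme $\mathbf{CH}^2_M$, whose identity component $J_M$ is a principally polarized abelian variety. Blowing up a smooth curve $C$ multiplies $\mathbf{CH}^2_M$ by $\mathbf{Pic}_C$. Blowing up a closed point multiplies it by an étale group scheme. Both operations respect the polarizations.
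- **(B3)** If $M$ is a smooth intersection of two quadrics, then $J_M$ is the polarized Jacobian of a genus two curve $\Gamma_M$. Geometrically, $\Gamma_M$ is the double cover of the pencil of quadrics branched at its six singular members. The variety of lines $F_M$ is a component of $\mathbf{CH}^2_M$, and $2[F_M]=[\mathbf{Pic}^1_{\Gamma_M}]$ in $H^1(k,J_M)$.

**Proposition 4.1.** *Let $X=\{Q_1=Q_2=0\}\subset\mathbb P^5$ be a smooth complete intersection of two quadrics. Let $D=X\cap\{Q_3=0\}$ be a quadric section with $(X,D)$ lc. If every curve on $D$ has even degree, then conclusions (2) and (3) of Theorem A hold.*

*Proof.* Consider the pencil
$$\mathcal X=\{Q_1=Q_2+tQ_3=0\}\subset\mathbb P^5\times T,$$
where $T\subset\mathbb A^1$ is the open set over which it is smooth. The divisor $\mathcal D=\mathcal X\cap\{Q_3=0\}$ equals $D\times T$ and is relatively anticanonical. Also $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O(1)$. So this is a boundary-fixing deformation. Let $M$ be its generic fibre, over $k=\mathbb C(t)$.

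**The threefold $M$ contains no $k$-line.** A line would give a morphism $\mathbb P^1\to\operatorname{Gr}(2,6)$, and hence a ruled surface $\Sigma\to\mathbb P^1$ with a morphism $e:\Sigma\to\mathbb P^5$. Let $h=e^*\mathcal O(1)$ and let $f$ be the fibre class, so that $h\cdot f=1$. With $t=t_1/t_0$ we have
$$e^*Q_1=0,\qquad t_0\,e^*Q_2+t_1\,e^*Q_3=0 .$$
Hence $e^*Q_3=t_0s$ and $e^*Q_2=-t_1s$ for some $s\in H^0(\Sigma,2h-f)$, and $e$ maps the zero locus of $s$ into $D$. If $s=0$, then $D$ contains lines. Otherwise $e_*\operatorname{div}(s)$ is a one-cycle on $D$ of odd degree
$$h\cdot(2h-f)=2h^2-1.$$
Both cases contradict the hypothesis.

**Proof of (2).** By (B1), $M$ is not $k$-rational. Theorem C now excludes a crepant birational map to any Calabi–Yau pair on $\mathbb P^3$.

**Proof of (3).** Apply Theorem C to $X'$ with $A=\mathcal O(1)$. After shrinking $T$, the embedded deformation $\mathcal X'$ is a family of smooth complete intersections of two quadrics. Its generic fibre $M'$ is $k$-birational to $M$.

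We now adapt the proof of (B1) in [BW]. Weak factorization [AKMW] and (B2) give an isomorphism respecting polarizations
$$\mathbf{CH}^2_M\times\mathbf{Pic}_C\times\Lambda\ \cong\ \mathbf{CH}^2_{M'}\times\mathbf{Pic}_{C'}\times\Lambda',$$
where $C,C'$ are smooth projective curves, possibly disconnected, and $\Lambda,\Lambda'$ are étale. The indecomposable factors of a principally polarized abelian variety are unique, and $J_M$ is geometrically indecomposable. So $J_M$ maps isomorphically onto either $J_{M'}$ or $\mathbf{Pic}^0_{C_1}$, where $C_1$ is a geometrically connected genus two component of $C'$.

Suppose the second case holds. Torelli's theorem gives $C_1\cong\Gamma_M$ over $k$. Projection to $\mathbf{Pic}_{C_1}$ identifies the torsor $F_M$ with $\mathbf{Pic}^d_{C_1}$ for some $d$. The canonical class of $C_1$ has degree two, so $2[F_M]=0$. By (B3), $\mathbf{Pic}^1_{\Gamma_M}$ has a $k$-point. Then so does every $\mathbf{Pic}^d_{C_1}$, and $M$ contains a $k$-line. This is a contradiction.

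Therefore $J_M\cong J_{M'}$, and $\Gamma_M\cong\Gamma_{M'}$. The two morphisms from $T$ to the coarse moduli space of genus two curves agree generically, so they agree at $0$. The six singular members of the pencil of quadrics determine a smooth intersection of two quadrics over $\mathbb C$. Hence $X\cong X'$. ∎

## 5. A maximal boundary with no curve of odd degree

Fix a smooth complete intersection of two quadrics $X\subset\mathbb P^5$ and a point $p\in X$.

### 5.1. Construction

Let $\mathbb T_p\cong\mathbb P^3$ be the embedded tangent space at $p$. The intersection $X\cap\mathbb T_p$ is a cone with vertex $p$, cut out by two quadrics. A surface in it would have degree at most two, whereas every surface in $X$ has degree divisible by four. So it is a finite union of lines through $p$. A general plane $\Pi\subset\mathbb T_p$ through $p$ therefore meets $X$ only at $p$.

Choose coordinates $[w:u:v:x:y:z]$ with $p=[1:0:\dots:0]$ and $\Pi=\{x=y=z=0\}$. The quadrics of $X$ restrict on $\Pi$ to a pencil of binary quadratic forms in $u,v$ without common zeros. After a linear change, this pencil is spanned by $u^2$ and $v^2$. So we may write
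$$Q_1=wx-u^2-R_1,\qquad Q_2=wy-v^2-R_2,\tag{3}$$
where $R_1,R_2$ are quadratic forms in $u,v,x,y,z$ that lie in the ideal $(x,y,z)$.

The hyperplane section $X\cap\{x=0\}$ has finitely many singular points. Indeed, along a complete curve of singular points, $dx$ would be a nowhere vanishing section of $N^\vee_{X/\mathbb P^5}(1)=\mathcal O_X(-1)^{\oplus2}$. At each singular point other than $p$ we have $(y,z)\neq(0,0)$. Adding a general multiple of $y$ to $z$, we may assume that $z\ne0$ at all these points.

Consider the linear system on $X$ spanned by $z^2,xz,x^2,xy$. Its base locus is $\{x=z=0\}$. At a base point other than $p$ we have $y\neq0$ and $dx|_X\ne0$, so every member with nonzero $xy$-coefficient is smooth there. By Bertini's theorem, a general member $D$ is smooth away from $p$. Completing the square and rescaling preserve the shape of (3), and give
$$D=X\cap\{z^2=x(x+y)\}.\tag{4}$$
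This complete intersection surface has at most one singular point, so it is normal and irreducible.

### 5.2. Degrees of curves

**Lemma 5.1.** *Every curve on $D$ has even degree.*

*Proof.* Let $C$ be the normalization of an irreducible curve on $D$. The sections $x,y,z$ of $\mathcal O_C(1)$ are not all zero, because $X\cap\Pi=\{p\}$. The moving part of the linear system they span defines a morphism to $\mathbb P^2$ with image in the smooth conic $z^2=x(x+y)$. So the moving part has even degree.

The fixed part is supported over $p$. At a point over $p$, set $w=1$. The multiplicity of the fixed part there is
$$\mu=\min(\operatorname{ord}x,\operatorname{ord}y,\operatorname{ord}z)=\min(\operatorname{ord}x,\operatorname{ord}y),$$
where the second equality follows from (4). All of $u,v,x,y,z$ vanish at $p$, so $\operatorname{ord}R_i>\mu$. By (3), $u^2=x-R_1$ and $v^2=y-R_2$. Hence
$$\mu=2\min(\operatorname{ord}u,\operatorname{ord}v).$$
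So the fixed part also has even degree. ∎

### 5.3. An snc model

**Lemma 5.2.** *The pair $(X,D)$ satisfies Theorem A(1).*

*Proof.* We blow up smooth centres and take crepant pullbacks. If the centre has codimension $c$ and the boundary has multiplicity $m$ along it, then the exceptional divisor has coefficient $m-c+1$.

Set $w=1$. By (3), $u,v,z$ are local coordinates on $X$ at $p$. Give them weights $1,1,2$. Then $x=u^2$ and $y=v^2$ modulo terms of weight at least three. So $D$ has local equation
$$z^2-u^2(u^2+v^2)+(\text{terms of weight}\ge5)=0 .$$
In particular, $p$ is a double point of $D$.

Blow up $p$. The exceptional plane has coefficient $0$. The transform of $D$ meets it only along the line $\{z=0\}$, and has multiplicity two along this line. Blow up the line. The new exceptional divisor $E$ has coefficient $1$. The strict transform $D_2$ of $D$ meets the exceptional locus only in the following two charts, in which $E=\{s=0\}$:
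$$
\begin{aligned}
(u,v,z)&=(su_1,\ s,\ s^2z_1): & z_1^2&=u_1^2(u_1^2+1)+s(\cdots),\\
(u,v,z)&=(s,\ sv_1,\ s^2z_1): & z_1^2&=1+v_1^2+s(\cdots).
\end{aligned}
$$
Thus $D_2\cap E$ is a reduced rational curve whose only singularity is a node $o$. The boundary $D_2+E$ is snc away from $o$.

By the Morse lemma with a parameter, in analytic coordinates at $o$ the boundary is
$$\{\xi\eta=s^j\}+\{s=0\}\tag{$*_j$}$$
for some $j\ge1$. The exponent is finite because $D_2$ is smooth outside $E$. We resolve this germ by induction on $j$; compare the dlt modification of the same germ in [MO, §2.1].

*Case $j\ge2$.* Blow up $o$. The exceptional plane has coefficient $1$. In the $\xi$-chart, the three boundary components are
$$\eta'=\xi^{j-2}s'^{\,j},\qquad s'=0,\qquad\xi=0.$$
They are snc with a triple point. The $\eta$-chart is symmetric. In the $s$-chart we obtain $(*_{j-2})$, which is snc if $j=2$.

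*Case $j=1$.* Blow up $o$. The exceptional plane has coefficient $0$, and both boundary components meet it in the same line. Blow up this line, which gives a divisor of coefficient $1$. In the chart $\eta=\xi\eta'$, $s=\xi^2s''$, the three components are
$$s''=\eta',\qquad s''=0,\qquad\xi=0.$$
They are snc with a triple point. The complementary chart of the second blow-up is given by $s=\xi s'$, $\xi=s'\xi'$. There the boundary is $\{\xi'\eta'=1\}+\{s'=0\}$, which is also snc. Exchanging $\xi$ and $\eta$ covers the rest of the boundary over $o$.

We obtain a smooth projective threefold $\widetilde X$ on which the crepant pullback $B$ of $D$ is reduced and snc, with a triple point. So $(X,D)$ is lc and maximal.

The exceptional components of $B$ and all its double curves are rational by construction. The transform of $D$ is a smooth projective surface with a reduced anticanonical curve that is nodal and singular, so it is rational [Duc, §1.3]. Finally, the dual complex of a maximal Calabi–Yau threefold pair is $S^2$ [KX, ¶33]. ∎

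Lemmas 5.1 and 5.2, together with Proposition 4.1, prove Theorem A.

## 6. Proof of Corollary B

Smooth intersections of two quadrics in $\mathbb P^5$ have three-dimensional moduli. So the statement about Conjecture 1 follows from Theorem A.

For $n\ge3$, take the product of snc pairs
$$(X_n,B_n)=(\widetilde X,B)\times(\mathbb P^1,0+\infty)^{n-3}.$$
Its dual complex is an iterated suspension of $S^2$, hence a PL sphere $S^{n-1}$. Its strata are rational. The lc places of an snc pair are toroidal, so the strata of any other dlt modification are birational to products of these strata with projective spaces. Thus the hypotheses of Conjecture 2 hold.

Suppose that $n>3$ and that $(X_n,B_n)$ has a toric model. The divisor $X_{n-1}\times\{0\}$ has log discrepancy zero, so it corresponds to a torus-invariant divisor on some smooth projective toric variety. Taking the residue of the volume form along this divisor gives a toric model of $(X_{n-1},B_{n-1})$. By induction we obtain a toric model of $(\widetilde X,B)$, contradicting Theorem A(2). ∎

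**Remark.** The obstruction depends on the boundary and not only on $X$. If a maximal boundary on the same $X$ contains a line, then projection from that line is a crepant birational map to a Calabi–Yau pair on $\mathbb P^3$. That pair has a toric model by Ducat's theorem.
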